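# Inverting integer matrices in softly optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the exact inverse of any nonsingular $n\times n$ matrix with $L$-bit integer entries in $\tilde O(n^3L)$ bit operations. This matches the worst-case size of the output and needs no fast matrix multiplication. The bound was previously known only for well-conditioned matrices, and only with randomization. The main tool extends a decomposition of Ghadiri, Nguyen and Yang from diagonally dominant matrices to all integer matrices. We also decide positive definiteness and compute the determinant deterministically in $\tilde O(n^\omega L)$ bit operations.

## 1. Introduction

Write $|Y|$ for the largest modulus of an entry of $Y$, and $\|Y\|$ for its spectral norm. For nonzero $A\in\mathbb Z^{n\times n}$, let $L=\lceil\log_2(2n|A|)\rceil$. Costs are counted in bit operations, and $\tilde O$ hides powers of $\log(nL)$. Fix any $\omega\le 3$ larger than the exponent of matrix multiplication. By the recent preprint [13], any $\omega>9/4$ will do.

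The inverse of $A$ has $O(n^3L)$ bits. This is tight up to a logarithmic factor: the bidiagonal matrix with diagonal $1$ and superdiagonal $-a$ has inverse entries $a^{j-i}$. Can the inverse always be computed in about the time needed to write it down?

### Previous results

**Inversion.** Chinese remaindering costs $\tilde O(n^{\omega+1}L)$. Three results improve on this.

- Storjohann [17] gave a Las Vegas algorithm of cost $\tilde O(n^3(L+\log\kappa))$, where $\kappa$ is the condition number. Since $\log\kappa$ can have order $nL$, this is quartic in the worst case.
- Birmpilis, Labahn and Storjohann [3] removed the dependence on $\kappa$ for the *fractional part* of $A^{-1}$, again with a Las Vegas algorithm. This leaves the integer part, which for a unimodular matrix is the whole inverse.
- The best general bound, recorded in August 2026, is $\tilde O(n^{\omega(1,1,2)}L)$, due to Klein and Reuter [10, 15]. Here $\omega(1,1,2)$ is the exponent of an $n\times n$ by $n\times n^2$ product, and [15] uses $\omega(1,1,2)<3.2501$. Rectangular multiplication has advanced since [18], but to my knowledge $\omega(1,1,2)=3$ is not known. With classical multiplication this bound is also quartic.

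**Definiteness and signature.** The best stated bounds I know go through the characteristic polynomial. The deterministic cost is $\tilde O(n^{\omega+1}L)$. The Monte Carlo algorithm of Kaltofen and Villard [9] had exponent about $2.7$ when published, and its exponent exceeds $\omega$ for every value of $\omega$. Villard's recent $O(n^\omega)$ bound [19] counts ring operations, not bit operations.

**Determinant.** Storjohann [16] achieved $\tilde O(n^\omega L)$ with a Las Vegas algorithm. The best deterministic bound is Reuter's $\tilde O(n^{\omega(1,1,2)}L)$. Her paper [15] asks whether randomization is needed to reach $\tilde O(n^\omega L)$.

### New results

**Theorem 1.** A deterministic algorithm computes all entries of $A^{-1}$ as reduced fractions, for every nonsingular $A\in\mathbb Z^{n\times n}$, in $\tilde O(n^3L)$ bit operations. Classical matrix multiplication suffices.

**Theorem 2.** There are deterministic algorithms for the following tasks.

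1. Decide whether $A$ is singular, in time $\tilde O(n^\omega L)$.
2. For symmetric nonsingular $A$, count the positive and the negative eigenvalues, in time $\tilde O(n^\omega L)$. With part 1, this decides positive definiteness.
3. For nonsingular $A$ and $0<\varepsilon<1$, compute a floating-point matrix within $\varepsilon\|A^{-1}\|$ of $A^{-1}$ in spectral norm, in time $\tilde O(n^\omega L')$, where $L'=L+\log(1/\varepsilon)$. There is no dependence on $\kappa$.

For singular symmetric $A$, a Las Vegas algorithm computes the inertia, and so decides positive semidefiniteness, in expected time $\tilde O(n^\omega L)$.

**Theorem 3.** A deterministic algorithm computes $\det A$ in time $\tilde O(n^\omega L)$.

### Method and credit

Ghadiri, Nguyen and Yang [7] approximate inverses of diagonally dominant matrices that may be exponentially ill-conditioned. They show that removing about $\sqrt n$ random coordinates leaves condition number $\exp(\tilde O(\sqrt n))$. The inverse is then a moderate-precision matrix plus a matrix of rank about $\sqrt n$. Their "threshold decay" eliminates the coordinates resolved at the current threshold, lowers the threshold, and continues with the rest. Their proofs rely on nonnegativity and random walks.

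We replace random walks by the inequality $|\det A|\ge1$, choose the coordinates deterministically, and use every scale. When $k$ coordinates remain, the threshold is $2^{-\Theta(nL/k)}$. This writes an approximate inverse as a sum of $O(\log n)$ layers, where a layer of rank $k$ needs only $O(nL/k)$ bits per entry. The representation has size $\tilde O(n^2L)$ and determines the integer part of $A^{-1}$ once the fractional part is known. It also drives a new deterministic procedure for the fractional part.

I also use ideas from the following work:

- additive preconditioning [14];
- the dimension–precision tradeoff of exact linear algebra [6, 16];
- derandomized volume sampling [1, 5] and recursive inverse updates [8];
- high-order lifting [16] and exact iterative refinement [20];
- outer product formulas [17], lattice enlargement [10], and rook pivoting [12].

Theorem 3 is a complement with a different source. Apart from our singularity test, it is a 2-adic adaptation of Villard's method [19], combined with [2].

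## 2. Numerical preliminaries

In Sections 2–4, matrices may be complex, *integral* means having entries in $\mathbb Z[\mathrm i]$, and rounding is entrywise to a nearest integral value. Real inputs give real outputs. Put $\operatorname{Re}W=(W+W^*)/2$. For an index set $S$, let $E_S$ consist of the corresponding columns of $I$, and put $D_S=E_SE_S^T$.

We use two standard facts.

**(F1)** Multiplication, division, extended gcd and continued-fraction reconstruction on $b$-bit numbers cost $\tilde O(b)$. Multiplying $k\times k$ matrices with $b$-bit entries costs $\tilde O(k^\omega b)$. See [11].

**(F2)** If $W$ is $k\times k$ and $k,\|W\|,\|W^{-1}\|\le2^p$, then $W^{-1}$ can be computed deterministically within $2^{-p}$ in time $\tilde O(k^\omega p)$ [4]. It suffices to know $W$ to $O(p)$ bits.

Call a $k\times k$ matrix $W$ **$p$-tame** if $k\le2^p$ and both $\operatorname{Re}W$ and $\operatorname{Re}W^{-1}$ are $\succeq2^{-p}I$. Then $\|W\|,\|W^{-1}\|\le2^p$.

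Since $\operatorname{Re}W^{-1}=W^{-1}(\operatorname{Re}W)W^{-*}$, the conditions $\operatorname{Re}W\succeq2^{-p}I$ and $k,\|W\|\le2^p$ imply that $W$ is $3p$-tame.

**Lemma 4.** Let $W$ be $p$-tame and known to $O(p\log 2k)$ bits. Each of the following costs $\tilde O(k^\omega p)$ in total.

(a) Compute, within $2^{-p}$, the pivots of Gaussian elimination on $W$ without exchanges. They have real part at least $2^{-p}$.

(b) Suppose the diagonal entries are changed once each, in order and adaptively, and $W$ stays $p$-tame. Report the current $(W^{-1})_{aa}$ within $2^{-p}$ just before the $a$-th change.

*Proof.* Let $C=W_{22}-W_{21}W_{11}^{-1}W_{12}$. For $y=(-W_{11}^{-1}W_{12}c,\;c)$ we have $c^*Cc=y^*Wy$. Also, $C^{-1}$ is a principal submatrix of $W^{-1}$. Hence Schur complements of $W$ are $p$-tame. So are principal submatrices, because their inverses are Schur complements of $W^{-1}$.

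Split the indices in half. For (a), recurse on $W_{11}$ and $C$.

For (b), first recurse on the Schur complement onto the first half. Diagonal changes in that half pass unchanged to this complement. Then apply those changes to $W$ and recurse on the Schur complement onto the second half. At leaf $a$, the matrix is the current value of $1/(W^{-1})_{aa}$.

Each child is obtained from its parent by at most one inversion and two products, on matrices of norm $2^{O(p)}$. Errors therefore grow by a factor $2^{O(p)}$ per level, and working precision $O(p\log2k)$ suffices. The cost obeys $T(k)\le2T(\lceil k/2\rceil)+\tilde O(k^\omega p)$. ∎

The next lemma replaces the random choice of coordinates in [7].

**Lemma 5 (selection).** Let $P$ be a $k\times k$ Hermitian matrix with $0\preceq P\preceq I$. Let $\tau=2^{-p}\le1/(2k)$, and suppose $P$ is known to $O(p\log2k)$ bits. In deterministic time $\tilde O(k^\omega p)$ we can either report failure or find a set $T$ with
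$$|T|>k/2,\qquad P_{TT}\succeq\frac{\tau}{32k}I.$$
Failure does not occur if at most $k/32$ eigenvalues of $P$ are below $\tau$.

*Proof.* Put $\eta=\tau/(64k)$. For $x\in[0,1]^k$ define
$$W(x)=P+\eta I+\operatorname{diag}(x),\qquad W'(x)=W(x)+\eta I+\tfrac1k\operatorname{diag}(x),$$
and let $\phi(x)=\det W'(x)/\det W(x)$. Both matrices are always $O(p)$-tame.

Start with every $x_a=k\eta$. In each coordinate, $\phi$ is a ratio of positive affine functions, so it is monotone. Thus one of the endpoints $0,1$ does not increase $\phi$.

Adding $\delta$ to $W_{aa}$ multiplies $\det W$ by $1+\delta(W^{-1})_{aa}$. This factor is at least $2^{-O(p)}$, being a ratio of two scalar Schur complements of tame matrices. The same holds for $W'$. By Lemma 4(b), we can therefore move the coordinates to endpoints in turn, increasing $\phi$ by a factor of at most $e^{1/(32k)}$ each time.

Let $S$ be the final set of ones, $T$ its complement, and $W$ the final matrix. Estimate $\eta\operatorname{tr}W^{-1}$ within $1/12$. Accept if $|S|<k/2$ and the estimate is at most $1/4$. On acceptance, $\eta\operatorname{tr}W^{-1}\le1/3$. Hence $W\succeq3\eta I$ and $P_{TT}=W_{TT}-\eta I\succeq2\eta I$, as required.

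Now assume the eigenvalue condition. Initially,
$$\phi=\prod_a\Big(1+\frac{2\eta}{\lambda_a(P)+(k+1)\eta}\Big)\le\exp\Big(\frac k{32}\cdot\frac2k+\frac{2k\eta}\tau\Big)=e^{3/32}.$$
So at the end $\phi\le e^{1/8}<7/6$. On the other hand, $W\preceq3I$ gives
$$\phi=\det\big(I+W^{-1/2}(\eta I+D_S/k)W^{-1/2}\big)\ge1+\eta\operatorname{tr}W^{-1}+\frac{|S|}{3k}.$$
Thus $|S|<k/2$ and $\eta\operatorname{tr}W^{-1}<1/6$, and we accept. ∎

## 3. Layered inverses

Let $M$ be a nonsingular integral $n\times n$ matrix. In this section and in Proposition 7, $L$ is any integer for which $X=2^L\ge16n|M|$.

A **layered inverse** of $M$ is a sum $Z=\sum_lU_lV_l$ of $O(\log2n)$ terms, stored in factored form, such that:

- $U_l$ is $n\times k_l$ and $V_l$ is $k_l\times n$, with $1\le k_l\le n$;
- their entries have $O(nL/k_l)$ bits before and after the binary point;
- $|Z-M^{-1}|\le X^{-10}$.

Transposing gives a layered inverse of $M^T$.

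**Lemma 6.** Given a layered inverse of $M$, we can compute the following deterministically.

(a) Any one entry of $Z$, in time $\tilde O(nL)$.

(b) For an integer $e\ge0$, a matrix $F$ with $O(L)$-bit entries that agrees with $X^{-e}M^{-1}$ within $X^{-9}$ modulo integral matrices, in time $\tilde O(n^\omega L)$.

(c) For $b=O(nL)$ and an integral vector $v$ with $|v|\le2^b$, the vector $M^{-1}v$ within $2^{-b}$, in time $\tilde O(n^2(b+L))$.

(d) For $k=|S|\le\min_lk_l$ and $b=O((nL/k)\log2n)$, the matrix $M^{-1}E_S$ within $2^{-b}$, in time $\tilde O(n^\omega L)$.

*Proof.* (a) Layer $l$ requires $k_l$ products of $O(nL/k_l)$-bit numbers.

(b) Expand one layer in base $X$, as $U_l=\sum_aU^{(a)}X^a$ and $V_l=\sum_cV^{(c)}X^c$. Each expansion has $O(n/k_l)$ integral digit matrices, with entries of modulus at most $2X$. Then
$$X^{-e}U_lV_l=\sum_hC_hX^{h-e},\qquad C_h=\sum_{a+c=h}U^{(a)}V^{(c)}.$$
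Each $C_h$ is a single $n\times O(n)$ by $O(n)\times n$ product with $O(L)$-bit entries.

Terms with $h\ge e$ are integral. Since $|C_h|=O(nX^2)$, there is an absolute constant $c_0$ such that the terms with $h<e-c_0$ contribute at most $X^{-10}$ over all layers. Sum the remaining $c_0$ terms of each layer.

(c) We use long division. Write $v=\sum_hv_hX^h$ in base $X$, with $v_h=0$ for $h<0$. Start with $r=0$. For $h$ from the top digit down to $h_0=-\lceil b/L\rceil$, set
$$r'=Xr+v_h,\qquad z_h=\operatorname{round}(Zr'),\qquad r=r'-Mz_h.$$
The bound $|M^{-1}r|\le1$ is invariant. Indeed, it gives $|r|\le X/16$, so the next $r'$ satisfies $|r'|\le X^2$ and $|Zr'-M^{-1}r'|\le X^{-7}$.

At the end,
$$M^{-1}v=\sum_hz_hX^h+X^{h_0}M^{-1}r.$$
There are $O(1+b/L)$ iterations. Each costs $\tilde O(n^2L)$ when $Z$ is applied in factored form.

(d) Write $Y\equiv Y'$ if $M^{-1}(Y-Y')$ is integral. Take $F$ from (b) with $e=0$.

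For integral $Y$ with $|Y|\le X^3$, put $y=FY-\operatorname{round}(FY)$. There is a matrix $x$ with $x-M^{-1}Y$ integral and $|x-y|\le X^{-5}$. In particular $|x|\le1$. The matrix $Mx$ is integral, so it equals $\operatorname{round}(My)$. Call it $\operatorname{red}(Y)$. Then
$$\operatorname{red}(Y)\equiv Y,\qquad|\operatorname{red}(Y)|\le X.$$

If $R\equiv aI$ and $Y$ is integral, then $RY\equiv aY$. Hence $R_0=\operatorname{red}(XI)$ and $R_{t+1}=\operatorname{red}(R_t^2)$ satisfy $R_t\equiv X^{2^t}I$.

Set $Y_0=\operatorname{red}(E_S)$, and $Y_{h+2^t}=\operatorname{red}(R_tY_h)$ for $0\le h<2^t$, treating these $h$ in one batch. This gives $Y_h\equiv X^hE_S$ for all $h\le H=\lceil b/L\rceil$. There are $O(n\log2n)$ columns in total, so the cost is $\tilde O(n^\omega L)$.

The reductions also supply each $x_h=M^{-1}Y_h$ within $X^{-5}$. The matrices $c_h=Xx_h-x_{h+1}$ are integral, so rounding finds them exactly. Now
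$$x_0=\sum_{h<H}c_hX^{-h-1}+X^{-H}x_H$$
gives $x_0$ within $2^{-b}$.

Finally, $M^{-1}E_S-x_0$ is integral, and we find it by rounding, using $ZE_S$. Since $k\le k_l$, computing $U_l(V_lE_S)$ costs $\tilde O((n/k_l)\,k_l^\omega\,(nL/k_l))$, which is $\tilde O(n^\omega L)$. ∎

## 4. Threshold decay for integer matrices

**Proposition 7.** Let $M$ be integral with $\operatorname{Re}M\succeq0$, and let $X=2^L\ge16n(|M|+1)$. In deterministic time $\tilde O(n^\omega L)$ we can either determine that $M$ is singular or compute a layered inverse of $M$.

*Proof.* We construct sets $[n]=S_0\supset S_1\supset\cdots$ of sizes $k_j$, with $k_{j+1}<k_j/2$. We maintain that
$$M_j=M+D_{S_j}$$
is nonsingular, and we maintain a layered inverse of it. Since $\operatorname{Re}M_0\succeq I$, (F2) gives a first layer of width $n$ with error at most $X^{-11}$. We stop when $S_j$ is empty.

**Round $j$.** Put $E=E_{S_j}$ and
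$$\Gamma=E^TM_j^{-1}E,\qquad N=I-\Gamma,\qquad b_j=\lceil32nL/k_j\rceil,\qquad\tau=4^{-b_j-1}.$$
For $x=M_j^{-1}y$, the assumption on $M$ gives
$$\|E^Tx\|^2\le\operatorname{Re}x^*M_jx=\operatorname{Re}x^*y.$$
Taking $y$ in the range of $E$ shows that $\Gamma^*\Gamma\preceq\operatorname{Re}\Gamma$. Therefore
$$N^*N\preceq\operatorname{Re}N\preceq I.\tag{1}$$
Taking arbitrary $y$, and repeating the argument for $M^*$, gives
$$\|E^TM_j^{-1}\|^2\le\|M_j^{-1}\|,\qquad\|M_j^{-1}E\|^2\le\|M_j^{-1}\|.\tag{2}$$

Apply Lemma 5 to $\operatorname{Re}N$ with threshold $\tau$. If it fails, report that $M$ is singular. Otherwise it returns $T\subseteq S_j$. Set $S_{j+1}=S_j\setminus T$ and $N_j=N_{TT}$.

Then $\operatorname{Re}N_j\succeq\frac{\tau}{32k_j}I$. So $N_j$ is $O(b_j)$-tame and $1+\|N_j^{-1}\|\le2^{3b_j}$. By the Woodbury identity, $M_{j+1}=M_j-D_T$ is nonsingular, and
$$M_{j+1}^{-1}=M_j^{-1}+\big(M_j^{-1}E_T\big)\big(N_j^{-1}E_T^TM_j^{-1}\big).\tag{3}$$
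In particular, if every round succeeds, then $M$ is nonsingular.

**A nonsingular $M$ never causes failure.** Suppose $m$ singular values of $M$ are below $2^{-b_j}$. Since $M$ is integral and $\|M\|\le X$,
$$1\le|\det M|\le2^{nL-mb_j}.$$
Hence $m\le k_j/32$.

The identity $M^{-1}-M_j^{-1}=M^{-1}EE^TM_j^{-1}$ gives
$$N^{-1}=I+E^TM^{-1}E.$$
So at most $m$ singular values of $N^{-1}$ exceed $2^{b_j+1}$. By (1), at most $m$ eigenvalues of $\operatorname{Re}N$ are below $\tau$, and Lemma 5 succeeds.

**Precision and cost.** By (2) and (3), $\|M_{j+1}^{-1}\|\le2^{3b_j}\|M_j^{-1}\|$. Since $\|M_0^{-1}\|\le1$ and the $k_j$ at least halve,
$$\log_2\|M_{j+1}^{-1}\|\le3\sum_{l\le j}b_l\le7b_j.$$
The same bound holds for $M_j^{-1}$. Thus both new factors in (3) have norm $2^{O(b_j)}$, with absolute constants.

Lemma 6(d), applied to $M_j$ and $M_j^T$, gives $M_j^{-1}E$ and $E^TM_j^{-1}$ to $O(b_j\log2n)$ bits. This supplies the input to Lemma 5. With (F2), it also gives the two factors in (3) to $O(b_j)$ bits, enough for their product to have error at most $X^{-11}$.

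Append these factors as a new layer. Its width satisfies $k_{j+1}<|T|\le k_j$. So its bit lengths are admissible, and Lemma 6(d) applies in later rounds. Each layer approximates the exact term in (3), so the layer errors simply add. There are at most $\log_2n+2\le X$ layers, for a total error of at most $X^{-10}$.

A round costs $\tilde O(n^\omega L+nk_j^{\omega-1}b_j)=\tilde O(n^\omega L)$. ∎

Return now to the real matrix $A$. Enlarge $L$ by a constant factor so that
$$X=2^L\ge16n(n|A|^2+1).$$
Hadamard's inequality gives $|\det A|\le X^n$.

**Corollary 8.** In deterministic time $\tilde O(n^\omega L)$ we can decide whether $A$ is singular and, if it is not, compute layered inverses of $A^TA$, $A$ and $A^T$.

*Proof.* Apply Proposition 7 to $A^TA$, with $X^2$ in place of $X$. As $A^{-1}=(A^TA)^{-1}A^T$, replacing each $V_l$ by $V_lA^T$ gives a layered inverse of $A$, with error at most $X^{-19}$. After stacking the base-$X$ digits of $V_l$, each replacement is one $O(n)\times n$ by $n\times n$ product with $O(L)$-bit entries. ∎

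## 5. The exact inverse: proof of Theorem 1

Apply Corollary 8 with $\omega=3$. It remains to find $A^{-1}$ exactly modulo 1. We will write it as a sum of at most $2n$ rank-one matrices whose denominators have total length $O(nL)$.

For a rational vector $y$, let $\{y\}$ be its entrywise fractional part. Let $\operatorname{den}(y)$ be the least positive integer $s$ for which $sy$ is integral.

### 5.1 Invariants

After $t\le2n$ steps we hold vectors $x_i\in\mathbb Z^{3n}$, $w_i\in\mathbb Z^n$ and rational $\rho_i\in[0,1)^n$, for $i\le t$. They define
$$B=\begin{pmatrix}A^{-1}\\0\end{pmatrix}-\sum_{i\le t}x_i\rho_i^T\in\mathbb Q^{3n\times n},\qquad G=(A\ \ w_1\cdots w_t\ \ 0)\in\mathbb Z^{n\times3n}.$$
The matrix $B$ is never formed. Put $r_i=\operatorname{den}(\rho_i)$. We maintain the following, all of which hold at $t=0$.

- **(I1)** $GB=I$, and the rows of $B$ after row $n+t$ are zero.
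- **(I2)** $BG$ is integral.
- **(I3)** $|A^{-1}w_i|\le1$ for all $i$. Hence $|G|\le n|A|$.
- **(I4)** $|x_i|\le Xr_i$ for all $i$, and $\sum_i\log_2r_i\le4nL$.

By (I1) and (I2), the lattice $\mathcal K=G\mathbb Z^{3n}$ satisfies
$$\mathcal K=\{v\in\mathbb Z^n:Bv\text{ is integral}\}\supseteq A\mathbb Z^n.$$
So for integral $v$, $\operatorname{den}(Bv)$ is the order of $v$ in $\mathbb Z^n/\mathcal K$, and it divides $\det A$.

By (I2), $BA$ is integral. So for integral $u$, the vector $A^TB^Tu$ is integral, and $\operatorname{den}(B^Tu)$ also divides $\det A$.

### 5.2 Exact evaluation

The next lemma charges for the actual denominator of a vector, which may be far smaller than $|\det A|$.

**Lemma 9.** Let $y=Bv$ or $y=B^Tv$, where $v$ is integral and $|v|\le2^\beta\le X^n$. We can compute $\{y\}$ exactly in time $\tilde O(n^2(L+\beta+\log\operatorname{den}(y)))$.

*Proof.* We first prove a gap property: *if a vector of either form is within $1/X$ of an integral vector $z$, then it is integral.* No bound on $v$ is needed here.

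If $y=Bv$, then $G(y-z)=v-Gz$ is integral, with entries of modulus at most $3n^2|A|/X<1$. Thus $v=Gz$, and $y=BGz$ is integral. If $y=B^Tv$, then $A^T(y-z)$ is integral with entries of modulus less than 1, so $y=z$.

Now try $b=L,2L,4L,\dots$. Approximate $y$ within $2^{-2b-2}$. Lemma 6(c) handles the term involving $A^{-1}$. The $i$-th rank-one term costs $\tilde O(n(\log r_i+L+\beta+b))$. By (I4), the total is $\tilde O(n^2(L+\beta+b))$.

Using continued fractions, seek in each coordinate a fraction with denominator at most $2^b$ within $2^{-2b-2}$ of the approximation. There is at most one. Accept the resulting vector $y'$ if all these fractions exist and the lcm $s$ of their denominators is at most $2^b$. Abandon the lcm computation once it exceeds $2^b$.

On acceptance, $|sy-sy'|\le2^{-b-1}<1/X$. The gap property, applied to $sv$, shows that $sy$ is integral. Hence $y=y'$. Acceptance is guaranteed once $2^b\ge\operatorname{den}(y)$. ∎

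We also need a simple observation. Let $g$ have $O(n)$ entries in $[0,1)$, and let $s=\operatorname{den}(g)$. Then $s$ and the entries of $sg$ have gcd 1. Successive extended gcds, with back-substitution modulo $s$, give an integral $u$ with
$$|u|<s,\qquad u^Tg\equiv1/s\pmod1$$
in time $\tilde O(n\log s)$. Call $u$ a *dual* of $g$.

### 5.3 Finding a pivot

Process $j=1,\dots,n$. Use Lemma 9 to test whether $Be_j$ is integral, and if so advance to the next $j$. Otherwise set $v=e_j$ and repeat the following pass.

1. Compute $g=\{Bv\}$, $s=\operatorname{den}(g)$, and a dual $u$ of $g$.
2. Compute $\rho=\{B^Tu\}$ and $r=\operatorname{den}(\rho)$.
3. If $r\le\max(s^2,X)$, accept. Otherwise replace $v$ by a dual of $\rho$.

After acceptance, perform the update of Section 5.4 and return to the same $j$.

In every pass, $\rho^Tv\equiv u^TBv\equiv1/s\pmod 1$, so $s$ divides $r$. After a rejection, the new $v$ satisfies $u^TBv\equiv1/r\pmod 1$. The next value of $s$ is therefore a multiple of $r$, and it exceeds $\max(s^2,X)$.

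Since $2\le s\le X^n$ throughout, there are $O(\log(nL))$ passes. If $s$ is the accepted value, then all denominators and duals in the search are bounded by $\max(s^2,X)$. The whole search costs
$$\tilde O(n^2(L+\log s)).\tag{4}$$

### 5.4 The update

Section 5.5 shows that $t<2n$ whenever a pivot is accepted. Let $f=n+t+1$. By (I1), $g$ vanishes from coordinate $f$ onwards.

Since $g-Bv$ is integral and $GB=I$, the vector $Gg$ is integral and lies in $v+\mathcal K$. By (I3), $|A^{-1}Gg|\le3n$. Using the layered inverse, find $z\in\mathbb Z^n$ with $|A^{-1}Gg-z|\le1$. Put
$$\hat g=g-\binom z0,\qquad w=G\hat g,\qquad x=s(\hat g-e_f).$$
Append $x,\rho,w$ to the stored vectors. The new matrices are
$$B'=B-x\rho^T,\qquad G'=G+we_f^T.$$
The cost is within (4). The vector $x$ is integral, and $|x|\le(3n+2)s\le Xr$. The choice of $z$ gives (I3).

For (I1), column $f$ of $G$ and row $f$ of $B$ are zero. Hence $G'B=I$ and $G'x=s(w-w)=0$. So $G'B'=I$. The rows of $B'$ after row $f$ remain zero.

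For (I2), first let $y\in\mathcal K$. Then $By$ is integral and $\rho^Ty\equiv u^TBy\equiv0\pmod 1$, so $B'y$ is integral. Next, modulo integral vectors,
$$B'v\equiv\hat g-x/s=e_f\equiv0.$$
Since $w\in v+\mathcal K$, all columns of $B'G'$ are integral.

### 5.5 Counting and output

A step replaces $\mathcal K$ by $\mathcal K+\mathbb Zv$, in which the old lattice has index $s$. So the accepted values $s_i$, including that of a pivot not yet applied, satisfy
$$\prod_is_i\le[\mathbb Z^n:A\mathbb Z^n]\le X^n.\tag{5}$$

A pivot accepted in its first pass puts a new $e_j$ into $\mathcal K$. This happens at most $n$ times. Every other pivot has $s_i>X$, which by (5) happens at most $n$ times. So there are at most $2n$ pivots.

Also $r_i\le s_i^2X$, so $\sum_i\log_2r_i\le4nL$. This completes (I4).

By (4) and (5), all searches and updates together cost $\tilde O(n^3L)$. So do the $n$ tests that find an integral column.

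At the end, $B$ is integral. Thus
$$(A^{-1})_{ac}\equiv\sigma_{ac}:=\sum_i(x_i)_a(\rho_i)_c\pmod1.$$
By (I4), the fractions in this sum have total length $O(nL)$. Adding them along a balanced binary tree costs $\tilde O(nL)$.

Lemma 6(a) gives the entry $Z_{ac}$ of the layered inverse of $A$ at the same cost. Finally,
$$(A^{-1})_{ac}=\sigma_{ac}+\operatorname{round}(Z_{ac}-\sigma_{ac}).$$
Reducing this fraction also costs $\tilde O(nL)$. Summing over the $n^2$ entries proves Theorem 1. ∎

## 6. Proof of Theorem 2

Part 1 is Corollary 8.

**Part 2.** For nonsingular $W$ with $\operatorname{Re}W\succeq0$, let $\theta(W)$ be the sum of the principal arguments of its eigenvalues. These eigenvalues are nonzero and lie in the closed right half-plane. So $\theta$ is continuous on such matrices, and $\theta(W)\equiv\arg\det W\pmod{2\pi}$.

Run Proposition 7 on $M=\mathrm iA$, for which $\operatorname{Re}M=0$. If $A$ has $n_+$ positive and $n_-$ negative eigenvalues, then $\theta(M)=\frac\pi2(n_+-n_-)$.

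In round $j$, for $0\le t\le1$,
$$\det(M_j-tD_T)=\det M_j\cdot\det\big((1-t)I+tN_j\big).$$
The last matrix has positive definite real part. So all three matrices are nonsingular, and all have positive semidefinite real part. The function
$$\theta(M_j-tD_T)-\theta(M_j)-\theta\big((1-t)I+tN_j\big)$$
is continuous, takes values in $2\pi\mathbb Z$, and vanishes at $t=0$. It therefore vanishes at $t=1$. Summing over the rounds,
$$\frac\pi2(n_+-n_-)=\theta(M_0)+\sum_j\theta(N_j).\tag{6}$$

For a tame $W$, the value $\theta(W)$ equals the sum of the principal arguments of its elimination pivots. This follows from the same continuity argument along $(1-t)I+tW$, where all pivots have positive real part.

Now $M_0$ is $O(L)$-tame and $N_j$ is $O(b_j)$-tame. Lemma 4(a) gives the arguments of their $2n$ pivots, each within $1/(8n)$, in time
$$\tilde O\Big(n^\omega L+\sum_jk_j^\omega b_j\Big)=\tilde O(n^\omega L).$$
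This evaluates (6) within $1/4$, which determines $n_+-n_-$. Together with $n_++n_-=n$, it gives both counts.

**Part 3.** Enlarge $L$ so that also $X\ge1/\varepsilon$. We have $\|A^{-1}\|_F\ge1/X$ and $\|A^{-1}\|_F^2=\operatorname{tr}(A^TA)^{-1}$. Lemma 6(a), applied to $A^TA$, estimates this trace within $X^{-9}$. So we can find an integer $e\ge0$ with
$$X^{e-3}\le\|A^{-1}\|_F\le X^{e-1}.$$
Take $F$ from Lemma 6(b) for $A$ and this $e$. Since $|X^{-e}A^{-1}|\le1/16$, the matrix $X^e(F-\operatorname{round}F)$ approximates $A^{-1}$ entrywise within $X^{e-9}$. Its error in spectral norm is at most $n^{3/2}X^{-6}\|A^{-1}\|\le\varepsilon\|A^{-1}\|$.

**Singular symmetric matrices.** Storjohann's Las Vegas algorithm [21] computes $r=\operatorname{rank}A$ in expected time $\tilde O(n^\omega L)$. Draw random primes of $O(\log(nL))$ bits until $A$ has rank $r$ modulo the prime. A nonzero $r\times r$ minor has at most $nL$ prime factors, so $O(1)$ draws suffice in expectation. Modular elimination then gives a column basis $J$.

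Write $A=A_{:,J}C$, where $C$ has rank $r$. Symmetry gives $A=C^TA_{JJ}C$. So $A_{JJ}$ is nonsingular and has the same numbers of positive and negative eigenvalues as $A$. Apply part 2 to it. ∎

## 7. Proof of Theorem 3

We follow Villard's block-halving scheme [19], with the prime 2 in the role of his homotopy variable. The extra observation is that a preconditioner of known determinant puts any nonsingular matrix into the form this requires.

**Preconditioning.** By Corollary 8, we may assume that $A$ is nonsingular. Pad it with an identity block so that $n$ is a power of two.

We use the following result of [2]. In deterministic time $\tilde O(n^\omega L)$ one can find a permutation matrix $P$, a unit upper triangular integer matrix $Q$, and a diagonal matrix $\Delta$ of powers of two, such that $A'=APQ\Delta^{-1}$ is integral with odd determinant. Reducing the off-diagonal entries of column $j$ of $Q$ modulo $\Delta_{jj}$ preserves these properties and gives $|A'|\le n|A|$.

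An LUP decomposition over $\mathbb F_2$ gives unit triangular $0/1$ matrices $T_1,T_2$ and a permutation matrix $P'$ with $T_1A'P'T_2\equiv I\pmod2$. Let $\Pi$ be the cyclic shift $e_j\mapsto e_{j+1}$, and put
$$\Lambda=T_1A'P'T_2\Pi\equiv\Pi\pmod2.$$
Then $\det A=\pm\det\Delta\det\Lambda$, with a known sign. For $k\ge1$, the entries of $\Lambda^k$ have $O(kL)$ bits.

**One level.** For $n=md$, put
$$Y=(e_1,e_{d+1},\dots,e_{(m-1)d+1}),\qquad H_k=Y^T\Lambda^kY.$$
Suppose $H_0,\dots,H_{2d-1}$ are known exactly. At the first level, $m=n$, they are $I$ and $\Lambda$.

Let $\mathcal C=(Y,\Lambda Y,\dots,\Lambda^{d-1}Y)$, and let $\mathcal O$ have block rows $Y^T\Lambda^k$ for $0\le k<d$. Modulo 2, both are known permutation matrices. So is the block Hankel matrix $\mathcal H=\mathcal O\mathcal C=(H_{a+c})_{0\le a,c<d}$.

Choose a sufficiently large power of two $\sigma=O(dL)$, and solve
$$\mathcal H\,(K_0;\dots;K_{d-1})\equiv(H_d;\dots;H_{2d-1})\pmod{2^\sigma}.$$
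To do so, solve recursively modulo $2^{\sigma/2}$, divide the residual by $2^{\sigma/2}$, and solve again. The base case applies a permutation. At precision $p$, multiplication by $\mathcal H$ is a product of $m\times m$ polynomial matrices of degree $O(d)$, and costs $\tilde O(m^\omega dp)$. The total is $\tilde O(m^\omega d\sigma)$.

Cancelling $\mathcal O$ gives $\Lambda^dY\equiv\sum_j\Lambda^jYK_j$. Hence
$$H_{k+d}\equiv\sum_{j<d}H_{k+j}K_j\pmod{2^\sigma}\qquad(k\ge0).$$
Equivalently, the product $\big(\sum_kH_kz^k\big)\big(I-\sum_jK_jz^{d-j}\big)$ is, modulo $2^\sigma$, a polynomial of degree below $d$. We can compute that polynomial from the known terms.

Newton inversion of the second factor now gives $H_0,\dots,H_{4d-1}$ modulo $2^\sigma$ in time $\tilde O(m^\omega d\sigma)$. Their entries have $O(dL)$ bits, so we recover them exactly. Their odd-indexed rows and columns are the input for level $m/2$.

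**The last level.** When $m=1$, the matrix $\mathcal C^{-1}\Lambda\mathcal C$ is a companion matrix modulo $2^\sigma$. Thus $\det\Lambda\equiv(-1)^{n-1}K_0\pmod{2^\sigma}$. By Hadamard's bound, a sufficiently large $\sigma=O(nL)$ determines $\det\Lambda$.

There are $1+\log_2n$ levels. Each costs $\tilde O(m^\omega d^2L)$, which is $\tilde O(n^\omega L)$. ∎
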